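\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{a4wide}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\title{Topology of the positive part of a geometric lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\LL}{\mathcal{L}}
\newcommand{\LP}{\mathcal{L}^{>0}}
\newcommand{\LT}{\mathcal{L}^{\geq t}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BM}{\mathrm{BM}}

\begin{document}

\maketitle

\begin{abstract}
The positive chamber complex of the symmetric group is a shellable ball, and it consists of the chains of sets of positive weight in a Boolean lattice. Mikhalkin and Ziegler conjectured that in any geometric lattice of rank $r$, the flats of positive weight form an $(r-3)$-connected poset. A proof was announced by Adiprasito and Bj\"orner, as the basis of their tropical Lefschetz theorems. We show that the conjecture is false, and that its rational version is true. The poset is always Cohen-Macaulay over $\QQ$, and for $r\geq4$ its fundamental group has Kazhdan's property~(T). Conversely, every group given by a presentation that satisfies \.Zuk's criterion for property~(T) is the fundamental group of such a poset. This includes all finite groups, and the Witt design on $22$ points gives an explicit example with group $\ZZ/2\ZZ$. We deduce that the Lefschetz section theorem for smooth tropical varieties in $\RR^N$ holds with rational coefficients and fails with integer coefficients.
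\end{abstract}

\section{Introduction}

Let $\LL$ be a geometric lattice of rank $r$, seen as the lattice of flats of a simple matroid on a set $E$. Give real weights to the elements of $E$, with sum zero, in such a way that no proper flat has weight zero. The {\it positive flat poset} $\LP$ is the set of proper flats of positive weight, ordered by inclusion. Geometrically, it describes the part of the Bergman fan of $\LL$ lying on one side of a generic hyperplane. Two known situations suggest that it should be highly connected.
\begin{itemize}
    \item If $\LL$ is Boolean, its Bergman fan is the Coxeter fan of the symmetric group, and the order complex of $\LP$ is the {\it positive chamber complex}. It is a shellable ball by a result of Bj\"orner~\cite{bjorner}. Douvropoulos and Josuat-Verg\`es~\cite[Section~5]{djv}, building on Bastidas, Hohlweg, and Saliola~\cite{bhs}, prove the same for every finite Coxeter group, and use it to describe the homology of the parabolic coset poset.
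    \item If we keep all proper flats regardless of their weight, the homology is concentrated in degree $r-2$ by Folkman's theorem~\cite{folkman}, and the poset is again shellable (see~\cite{wachs}).
\end{itemize}
Mikhalkin and Ziegler~\cite{mz} conjectured in 2008 that $\LP$ is $(r-3)$-connected for every geometric lattice. In the preprint~\cite{ab}, Adiprasito and Bj\"orner state this as a theorem, in the stronger form that $\LP$ is homotopy Cohen-Macaulay. They derive from it Lefschetz section theorems for smooth tropical varieties.

We show that the conjecture, and hence this statement of~\cite{ab}, is false. We also determine what is true in its place.
\begin{itemize}
    \item In Theorem~\ref{theo:CM}, we prove that $\LP$ is always Cohen-Macaulay over $\QQ$. The same argument shows that $\pi_1(\LP)$ has Kazhdan's property~(T) when $r\geq4$ (Theorem~\ref{theo:T}).
    \item In Theorem~\ref{theo:witt}, we give a lattice of rank $4$ with $22$ atoms such that $\pi_1(\LP)=\ZZ/2\ZZ$. This counterexample can be checked by hand, and does not depend on Section~\ref{sec:rational}.
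    \item In Theorem~\ref{theo:zuk}, we prove a partial converse of Theorem~\ref{theo:T}: every group with a presentation satisfying \.Zuk's spectral criterion for property~(T) is $\pi_1(\LP)$ for some lattice of rank $4$. In particular every finite group occurs, and every finitely presented group occurs as a subgroup. For each $r\geq4$, the possible groups $\tilde H_{r-3}(\LP;\ZZ)$ are exactly the finite abelian groups (Corollary~\ref{coro:homology}).
\end{itemize}

The proof of the positive results combines Garland's method~\cite{garland} with the Hodge theory of matroids due to Adiprasito, Huh, and Katz~\cite{ahk}. It is in the spirit of the rational vanishing theorems for boundary complexes of affine varieties (see Payne~\cite{payne}). The converse is obtained by a probabilistic construction.

The consequences for tropical varieties are given in Section~\ref{sec:lefschetz}. We prove the Lefschetz section theorem for rational Borel-Moore homology, and give a counterexample of dimension $6$ over the integers. We are not aware of an earlier counterexample to the conjecture. None of our proofs relies on~\cite{ab}, and we have not tried to identify the step at fault there.

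\section{The positive flat poset}
\label{sec:def}

We refer to Oxley~\cite{oxley} for matroids and to Wachs~\cite{wachs} for poset topology. Topological statements about a poset refer to its order complex. A flat is {\it proper} if it is neither $\varnothing$ nor $E$. A {\it weight} is a map $\omega:E\to\RR$, and we write $\omega(F):=\sum_{a\in F}\omega(a)$. In order to deal with intervals, it is convenient to allow thresholds other than $0$.

\begin{defi}
For a weight $\omega$ and a real number $t\leq\min(0,\omega(E))$, let
\[
    \LT:=\big\{F\in\LL \;:\; F\text{ is proper},\ \omega(F)\geq t\big\}.
\]
The weight is {\it generic} if $\omega(E)=0$ and no proper flat has weight $0$. In that case, the {\it positive flat poset} is $\LP:=\LL^{\geq0}$.
\end{defi}

A small perturbation of a generic weight does not change $\LP$. Stronger notions of genericity would therefore make no difference in our counterexamples.

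\begin{prop}\label{prop:interval}
Let $F<G$ in $\LT\cup\{\varnothing,E\}$, and let $\LL'$ be the interval $[F,G]$ of $\LL$. The elements of $\LT$ strictly between $F$ and $G$ form a poset $(\LL')^{\geq t'}$, for some weight on $\LL'$ and some threshold $t'$ as in the definition.
\end{prop}

\begin{proof}
The atoms of $\LL'$ are the flats $F'\leq G$ that cover $F$, and the sets $F'\setminus F$ partition $G\setminus F$. Give $F'$ the weight $\omega(F')-\omega(F)$. Then each $F''\in\LL'$ has weight $\omega(F'')-\omega(F)$. The number $t':=t-\omega(F)$ satisfies $t'\leq0$ and $t'\leq\omega(G)-\omega(F)$.
\end{proof}

The {\it Bergman fan} $B(\LL)\subset\RR^E/\RR(1,\dots,1)$ is the set of vectors $x$ such that $\{a\in E: x_a\geq c\}$ is a flat for every $c\in\RR$. It is the union of the simplicial cones spanned by the indicator vectors of the flats in a chain of proper flats~\cite{ak}. The {\it link} of a union of cones is its intersection with a sphere centered at the origin. Thus the link of $B(\LL)$ is the order complex of the proper part of $\LL$. Weights with $\omega(E)=0$ are the linear forms on the ambient space.

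\begin{lemm}\label{lemm:half}
Let $\Sigma$ be a finite polyhedral fan, and $\omega$ a linear form that vanishes on its lineality space. The link of $|\Sigma|\cap\{\omega\geq0\}$ deformation retracts onto the link of the subfan of cones contained in $\{\omega\geq0\}$. In particular, if $\omega(E)=0$ then the link of $B(\LL)\cap\{\omega\geq0\}$ is homotopy equivalent to $\LL^{\geq0}$.
\end{lemm}

\begin{proof}
The lineality space only contributes a join with a sphere, so we can assume that the cones are pointed. Go through the cones $C$ on which $\omega$ takes both signs, by decreasing dimension. When we reach $C$, the link of $C\cap\{\omega=0\}$ is a free facet of the link of $C\cap\{\omega\geq0\}$, and we collapse this pair of cells. What remains at the end is the link of the subfan.
\end{proof}

Let $\LL_1$ and $\LL_2$ be geometric lattices of ranks $r_1,r_2\geq2$, on sets $E_1$ and $E_2$ with $E_1\cap E_2=\{p\}$. Their {\it parallel connection} is the geometric lattice of rank $r_1+r_2-1$ whose flats are the sets $F\subset E_1\cup E_2$ such that $F\cap E_i\in\LL_i$ for $i=1,2$. It is known to correspond to the product of Bergman fans (see Shaw and Werner~\cite{sw}).

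\begin{prop}\label{prop:join}
Given generic weights $\omega_i$ on $\LL_i$, there is a generic weight on the parallel connection $\LL$ such that $\LP$ is homotopy equivalent to the join $\LP_1*\LP_2$.
\end{prop}

\begin{proof}
Extend each $\omega_i$ by zero, and let $\omega:=\omega_1+c\,\omega_2$ with $c>0$. If $F$ is a proper flat of $\LL$, then at least one of $F\cap E_1$ and $F\cap E_2$ is proper. So $\omega$ is generic for all but finitely many $c$.

Normalizing vectors by $x_p=0$ identifies $B(\LL)$ with $B(\LL_1)\times B(\LL_2)$. A product of two cones lies in $\{\omega\geq0\}$ if and only if each factor lies in $\{\omega_i\geq0\}$. The result follows by applying Lemma~\ref{lemm:half} to the usual fan structure on $B(\LL)$ and to the product structure.
\end{proof}

Our examples of rank $4$ are all {\it paving}. This means that they are given by a family of at least two subsets of $E$, called {\it planes}, such that each plane has at least three elements and each triple is contained in exactly one plane. The proper flats are then the points, the pairs, and the planes (see~\cite[Section~2.1]{oxley}).

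\section{Rational homology}
\label{sec:rational}

In this section, $r\geq2$ and $n:=r-1$. The {\it Chow ring} $A=\bigoplus_{i=0}^nA^i$ of $\LL$ is the commutative $\RR$-algebra with a generator $x_F$ of degree $1$ for each proper flat $F$, and relations
\[
    x_Fx_G=0\quad\text{for $F,G$ incomparable},
    \qquad
    \sum_{F\ni a}x_F=\sum_{F\ni b}x_F\quad\text{for }a,b\in E.
\]
For a set $\sigma$ of proper flats, let $x_\sigma:=\prod_{F\in\sigma}x_F$. There is a linear map $\deg:A^n\to\RR$ such that $\deg(x_\sigma)=1$ for every maximal chain $\sigma$.

A function $\psi$ on the subsets of $E$ is {\it strictly submodular} if $\psi(I)+\psi(J)>\psi(I\cap J)+\psi(I\cup J)$ whenever $I$ and $J$ are incomparable. We need the Hodge-Riemann relations in degrees $0$ and $1$.

\begin{prop}[Adiprasito, Huh, and Katz~\cite{ahk}]\label{prop:ahk}
Let $\psi$ be strictly submodular with $\psi(\varnothing)=\psi(E)=0$, and let $\ell:=\sum_F\psi(F)x_F$. For every chain $\tau$ of proper flats, possibly empty:
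\begin{enumerate}
    \item[(i)] $\deg(x_\tau\ell^{\,n-|\tau|})>0$,
    \item[(ii)] if $|\tau|\leq n-2$, the bilinear form $(a,b)\mapsto\deg(x_\tau\ell^{\,n-|\tau|-2}ab)$ on $A^1$ is negative semidefinite on the orthogonal of $\ell$.
\end{enumerate}
\end{prop}

For $\tau=\varnothing$, this is contained in~\cite[Theorem~1.4]{ahk}. In general, the quotient of $A$ by the annihilator of $x_\tau$ is the tensor product of the Chow rings of the intervals cut out by $\tau$, and the relations pass to tensor products. See also~\cite{adh}, where the statement for all $\tau$ is part of the assertion that Bergman fans are Lefschetz.

Fix a weight $\omega$ and $t\leq\min(0,\omega(E))$, and let $X$ be the order complex of $\LT$.

\begin{lemm}\label{lemm:psi}
There is a strictly submodular $\psi$ with $\psi(\varnothing)=\psi(E)=0$, which is positive on $\LT$ and negative on the other proper flats.
\end{lemm}

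\begin{proof}
Let $\psi_0(I):=\omega(I)-t$ for $\varnothing\neq I\neq E$, and $\psi_0(\varnothing)=\psi_0(E):=0$. This function is obtained from the modular function $\omega-t$ by lowering its values at $\varnothing$ and $E$, so it is submodular. The function $I\mapsto|I|\cdot|E\setminus I|$ is strictly submodular. Adding a small positive multiple of it to $\psi_0$ gives the result.
\end{proof}

Fix such a $\psi$. Put $y_F:=\psi(F)x_F$ and $y_\sigma:=\prod_{F\in\sigma}y_F$, and define
\[
    \ell:=\sum_{F}y_F,
    \qquad
    \ell_+:=\sum_{F\in\LT}y_F,
    \qquad
    w(\sigma):=\deg\big(y_\sigma\ell^{\,n-|\sigma|}\big)\quad\text{for }\sigma\in X.
\]
By Proposition~\ref{prop:ahk}(i), we have $w(\sigma)>0$. The difference $\ell_+-\ell$ is a nonnegative combination of generators $x_F$ with $F\notin\LT$. Such an $F$ does not belong to any face $\sigma\in X$, so $x_\sigma x_F$ is either zero or the monomial of a chain. Using Proposition~\ref{prop:ahk}(i) again, we get
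\begin{equation}\label{eq:boundary}
    \deg\big(y_\sigma\,\ell_+\,\ell^{\,n-|\sigma|-1}\big)\geq w(\sigma)
    \qquad\text{for }\sigma\in X,\ |\sigma|\leq n-1.
\end{equation}
For $\sigma=\varnothing$ this shows that $\ell_+\neq0$, so that $\LT$ is nonempty.

A cochain of degree $j-1$ is an alternating function $f$ on the ordered faces of $X$ with $j$ vertices. We include the empty face, so that we compute reduced cohomology. Put $\|f\|^2:=\sum_\sigma w(\sigma)|f(\sigma)|^2$, where each face is counted once. The adjoint $d^*$ of the coboundary $d$ is given by
\[
    w(\tau)\,(d^*f)(\tau)=\sum_{F}w(F\tau)f(F\tau).
\]
Here $F$ runs over the vertices of the link of $\tau$ in $X$, and $F\tau$ denotes concatenation.

In positive degrees, we also allow cochains with values in a local system of real Hilbert spaces. The fibers over the closed star of a nonempty face are canonically identified, so the formulas keep their meaning.

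\begin{prop}\label{prop:bochner}
Let $f$ be a cochain of degree $j-1$ on $X$, with $1\leq j\leq n-1$. Then
\[
    \|df\|^2+\|d^*f\|^2\geq\|f\|^2.
\]
\end{prop}

\begin{proof}
For a face $\tau\in X$ with $j-1$ vertices, define
\[
    Q_\tau(a,b):=\deg\big(y_\tau\ell^{\,n-j-1}ab\big),
    \qquad
    g_\tau:=\sum_F f(F\tau)\,y_F.
\]
We have $Q_\tau(\ell,\ell)=w(\tau)$ and $Q_\tau(g_\tau,\ell)=w(\tau)(d^*f)(\tau)$. So $g_\tau-(d^*f)(\tau)\,\ell$ is orthogonal to $\ell$, and Proposition~\ref{prop:ahk}(ii) gives $Q_\tau(g_\tau,g_\tau)\leq w(\tau)|(d^*f)(\tau)|^2$. (For vector values, apply this to each coordinate in an orthonormal basis and add.) Summing over $\tau$, we get
\begin{equation}\label{eq:hodge}
    \sum_\tau Q_\tau(g_\tau,g_\tau)\leq\|d^*f\|^2.
\end{equation}

Let us expand the left-hand side. The terms coming from the squares $y_F^2$ add up to
\begin{equation}\label{eq:diag}
    \sum_{|\sigma|=j}|f(\sigma)|^2\sum_{F\in\sigma}\deg\big(y_\sigma y_F\ell^{\,n-j-1}\big).
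\end{equation}
A term coming from $y_Fy_G$ with $F\neq G$ vanishes unless $\rho=FG\tau$ is a chain. In that case $\rho$ is a face of $X$, and the term is $w(\rho)\langle f(F\tau),f(G\tau)\rangle$.

Fix a face $\rho=(F_0,\dots,F_j)$ and put $f_a:=(-1)^af(\rho\setminus F_a)$, so that $df(\rho)=\sum_af_a$. If $\tau=\rho\setminus\{F_a,F_b\}$, then $\langle f(F_a\tau),f(F_b\tau)\rangle=-\langle f_a,f_b\rangle$. The total contribution of $\rho$ is therefore
\[
    -w(\rho)\sum_{a\neq b}\langle f_a,f_b\rangle
    =w(\rho)\Big(\sum_a|f_a|^2-|df(\rho)|^2\Big).
\]
The sum of these contributions over $\rho$ is
\begin{equation}\label{eq:offdiag}
    \sum_{|\sigma|=j}|f(\sigma)|^2\sum_{F\in\LT\setminus\sigma}\deg\big(y_\sigma y_F\ell^{\,n-j-1}\big)\;-\;\|df\|^2.
\end{equation}
Adding~\eqref{eq:diag} and~\eqref{eq:offdiag}, and then using~\eqref{eq:boundary}, we obtain
\[
    \sum_\tau Q_\tau(g_\tau,g_\tau)
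    =\sum_{|\sigma|=j}|f(\sigma)|^2\deg\big(y_\sigma\ell_+\ell^{\,n-j-1}\big)-\|df\|^2
    \geq\|f\|^2-\|df\|^2.
\]
Comparing with~\eqref{eq:hodge} completes the proof.
\end{proof}

In the degrees covered by the proposition, the Laplacian $dd^*+d^*d$ is a bounded self-adjoint operator which is at least $1$, so it is invertible. It follows that the cohomology vanishes in these degrees. Indeed, write a cocycle as $f=dd^*g+d^*dg$. Then $\|d^*dg\|^2=\langle dg,df\rangle=0$, so that $f=d(d^*g)$.

\begin{theo}\label{theo:CM}
For every geometric lattice $\LL$ of rank $r\geq2$, every weight $\omega$, and every $t\leq\min(0,\omega(E))$, the poset $\LT$ is Cohen-Macaulay over $\QQ$, of dimension $r-2$.
\end{theo}

\begin{proof}
We have seen that $\LT$ is nonempty, and that $\tilde H^i(\LT;\RR)=0$ for $0\leq i\leq r-3$. By Proposition~\ref{prop:interval}, the same applies to every open interval $(F,G)$ of $\LT\cup\{\varnothing,E\}$ such that $[F,G]$ has rank $r'\geq2$ in $\LL$. Since these intervals are nonempty, every maximal chain of $\LT$ is a maximal chain of proper flats. So $(F,G)$ has dimension $r'-2$, and its reduced rational homology vanishes in smaller degrees. This is the Cohen-Macaulay property.
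\end{proof}

\begin{theo}\label{theo:T}
If moreover $r\geq4$, the group $\pi_1(\LT)$ has property~(T).
\end{theo}

\begin{proof}
The complex $X$ is finite and connected. Let $\mathcal{E}$ be an orthogonal representation of $\pi_1(X)$ on a real Hilbert space. The case $j=2$ of Proposition~\ref{prop:bochner} gives $H^1(\pi_1(X);\mathcal{E})=H^1(X;\mathcal{E})=0$. By the Delorme-Guichardet theorem~\cite[Theorem~2.12.4]{bhv}, the vanishing of these groups for all $\mathcal{E}$ is equivalent to property~(T).
\end{proof}

\section{The case of the Witt design}
\label{sec:witt}

The Witt design is the Steiner system $S(3,6,22)$. We recall its classical construction from a biplane on $16$ points (see Cameron and van Lint~\cite{cvl}), with all the verifications that we need.

Consider the quotient of $\mathbb{F}_2^6$ by the vector $(1,\dots,1)$, and let $e_1,\dots,e_6$ be the images of the basis vectors. Let $P$ be the subgroup formed by the $16$ classes of even weight, and $P'$ the set of the $16$ classes of odd weight. The nonzero elements of $P$ are the sums $e_i+e_j$, so they are the $15$ edges of the complete graph $K_6$. Three distinct edges have sum $0$ if and only if they form a triangle or a perfect matching. In particular, each perfect matching $M$ gives a subgroup $P_M:=M\cup\{0\}$ of order $4$.

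Let $Z$ be the set of partitions of the edges of $K_6$ into five perfect matchings. There are six of them. Each perfect matching belongs to exactly two, and any two have exactly one perfect matching in common. Put $E:=P\uplus Z$, and define three kinds of planes:
\begin{itemize}
    \item the sets $N(y):=\{y+e_1,\dots,y+e_6\}$, for $y\in P'$,
    \item the sets $(x+P_M)\cup\{z,z'\}$, where $x\in P$, and $z,z'$ are the two elements of $Z$ that contain the perfect matching $M$,
    \item the set $Z$.
\end{itemize}

\begin{lemm}
Each triple of elements of $E$ is contained in exactly one plane.
\end{lemm}

\begin{proof}
Consider three points of $P$. If their differences form a triangle, they can be written $x$, $x+e_i+e_j$, $x+e_i+e_k$, and the plane is $N(x+e_i)$. If their differences form a perfect matching $M$, the plane is given by their coset modulo $P_M$. For a triple $\{x,x',z\}$ with $x,x'\in P$ and $z\in Z$, the edge $x+x'$ lies in exactly one perfect matching of $z$. For a triple $\{x,z,z'\}$, we use the unique perfect matching common to $z$ and $z'$. Finally, three points of $Z$ lie only in the plane $Z$.
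\end{proof}

We thus have a paving geometric lattice of rank $4$, for which the conjecture of Mikhalkin and Ziegler predicts that $\LP$ is simply connected.

\begin{theo}\label{theo:witt}
Let $\LL$ be the lattice of the Witt design, and let $\omega$ be equal to $3$ on $P$ and to $-8$ on $Z$. Then $\omega$ is generic, and $\LP$ is homeomorphic to the quotient of the $2$-skeleton of the $6$-dimensional cube by the antipodal map. In particular,
\[
    \pi_1(\LP)\simeq\ZZ/2\ZZ.
\]
\end{theo}

\begin{proof}
We have $\omega(E)=16\cdot3-6\cdot8=0$. The pairs have weights $6$, $-5$, or $-16$, and the three kinds of planes have weights $18$, $-4$, and $-48$. So $\omega$ is generic. The positive flats are the $16$ points of $P$, the $120$ pairs in $P$, and the $16$ planes $N(y)$.

The set $P\cup P'$ is the vertex set of the quotient of the cube. We identify the plane $N(y)$ with the vertex $y$. The relations $x\in N(y)$ are then the edges of the quotient.

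A pair $\{x,x+e_i+e_j\}$ lies in exactly two positive planes, namely $N(x+e_i)$ and $N(x+e_j)$. So its star in the order complex is a cone over the $4$-cycle
\[
    x,\quad x+e_i,\quad x+e_i+e_j,\quad x+e_j.
\]
We identify this star with the square bounded by this cycle. Each square of the quotient is obtained exactly once, from its two vertices in $P$. This gives the homeomorphism.

The $2$-skeleton of the cube is simply connected, and the antipodal map acts freely on it. The fundamental group of the quotient is therefore $\ZZ/2\ZZ$.
\end{proof}

\begin{rema}
This poset is not shellable, since it is not Cohen-Macaulay over $\mathbb{F}_2$. So the shellability of the positive chamber complex has no analog for general geometric lattices.
\end{rema}

\section{Fundamental groups}
\label{sec:groups}

The goal of this section is to show that Theorem~\ref{theo:T} is close to being the only restriction on the fundamental group. We use a weighted form of the criterion of \.Zuk~\cite{zuk}; see also Ballmann and \'Swi\k{a}tkowski~\cite{bs}.

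\begin{defi}\label{defi:zuk}
Let $S$ be a finite set with an involution $s\mapsto\bar s$. Let $\nu$ be a probability measure on $S^3$ which is {\it symmetric}, {\it i.e.}, invariant under
\[
    (s_1,s_2,s_3)\mapsto(s_2,s_3,s_1)
    \qquad\text{and}\qquad
    (s_1,s_2,s_3)\mapsto(\bar s_3,\bar s_2,\bar s_1).
\]
Assume that its marginal $\mu$ on $S$ has full support. The triples in the support of $\nu$ are called {\it relations}, and they define the group
\[
    \Gamma:=\big\langle\, S \;\big|\; s\bar s=1\text{ for }s\in S,\quad s_1s_2s_3=1\text{ for each relation }(s_1,s_2,s_3)\,\big\rangle.
\]
Let $U\subset L^2(S,\mu)$ be the space of real functions of mean zero. For $f\in U$ and a signed measure $\theta$ on $S^3$, put
\[
    \theta[f]:=\sum_{s_1,s_2,s_3}\theta(s_1,s_2,s_3)f(\bar s_1)f(s_2).
\]
We call $\Gamma$ a {\it \.Zuk group} if there is $0<\lambda<\frac12$ such that $\nu[f]\leq\lambda\|f\|^2$ for all $f\in U$.
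\end{defi}

The {\it link graph} has vertex set $S$, and an edge between $\bar s_1$ and $s_2$ for each relation. The condition says that the second largest eigenvalue of the random walk defined by $\nu$ on this graph is less than $\frac12$. In particular, the link graph is connected. Here are some examples.
\begin{itemize}
    \item Every finite group $G$ is a \.Zuk group. Take $S=G$, and $\nu$ uniform on the triples with product $1$. Then $\nu[f]=0$ for all $f\in U$.
    \item The groups of Cartwright, Mantero, Steger, and Zappa~\cite{cmsz}, which act simply transitively on the vertices of a building of type $\tilde A_2$ and order $q$, are infinite \.Zuk groups with $\lambda=\sqrt q/(q+1)$.
    \item Random triangular presentations give \.Zuk groups that are infinite and hyperbolic~\cite{kk,zuk}.
\end{itemize}

\begin{theo}\label{theo:zuk}
For every \.Zuk group $\Gamma$, there is a geometric lattice $\LL$ of rank $4$ with a generic weight such that $\pi_1(\LP)\simeq\Gamma$.
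\end{theo}

The idea is to label the edges of a large complete graph at random by elements of $S$, and to place each triangle which is not a relation inside a plane of negative weight. The following lemma says how efficiently this has to be done.

\begin{lemm}\label{lemm:blocks}
Let $P$ be a finite set with a nonempty family of subsets, called {\it blocks}, of sizes between $3$ and $k$. Give each block a color in a set $Z$. Assume that:
\begin{itemize}
    \item two blocks have at most two points in common, and at most one if they have the same color,
    \item $k|Z|<|P|$.
\end{itemize}
Let $K$ be the simplicial complex on $P$ formed by all points, all pairs, and the triples contained in no block. Then the face poset of $K$ is $\LP$ for some geometric lattice of rank $4$ with a generic weight.
\end{lemm}

\begin{proof}
Let $E:=P\uplus Z$. For each block $B$ of color $z$, take $B\cup\{z\}$ as a plane. Two of these sets have at most two points in common. We get a paving lattice by taking as further planes all the triples of $E$ contained in none of them.

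Let $\omega$ be equal to $1$ on $P$ and to $-|P|/|Z|$ on $Z$, so that $\omega(E)=0$. A proper flat has at most $k$ points in $P$, so its weight is negative if it meets $Z$. The proper flats contained in $P$ have positive weight, and they are the nonempty faces of $K$.
\end{proof}

From now on, we fix $S$, $\nu$, $\mu$, and $\lambda$ as in Definition~\ref{defi:zuk}, and a constant $C$ such that
\begin{equation}\label{eq:C}
    2<C<1/\lambda.
\end{equation}
A {\it labeling} of a set is a map $\gamma$ from its ordered pairs of distinct elements to $S$, such that $\gamma(b,a)=\overline{\gamma(a,b)}$. A random labeling is {\it exchangeable} if its law is invariant under permutations of the set. Its {\it triangle law} is then the law of $(\gamma(a,b),\gamma(b,c),\gamma(c,a))$ for distinct $a,b,c$. This is a symmetric measure on $S^3$. For example, independent labels of law $\mu$ give the product measure $\mu^3$.

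The next lemma provides the distribution of the labels inside a block. It uses the second inequality in~\eqref{eq:C}, while the first one will be used to count colors.

\begin{lemm}\label{lemm:law}
For every sufficiently large odd $k$, there is an exchangeable labeling of a $k$-element set whose triangle law is
\[
    p_k:=\Big(1+\frac Ck\Big)\mu^3-\frac Ck\,\nu.
\]
\end{lemm}

\begin{proof}
Let $\mathcal{V}$ be the space of symmetric signed measures on $S^3$ with total mass $0$. Let $\mathcal{O}\subset\mathcal{V}$ be the open convex cone of those $\theta$ such that $\theta[f]>0$ for all nonzero $f\in U$. Let $\mathcal{R}$ be the set of triangle laws of exchangeable labelings of $\mathbb{N}$. It is convex and contains $\mu^3$. We first prove:
\begin{equation}\label{eq:claim}
    \text{every compact subset of $\mathcal{O}$ is contained in $T\cdot(\mathcal{R}-\mu^3)$ for some $T>0$.}
\end{equation}

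Expand the density of $\theta\in\mathcal{V}$ with respect to $\mu^3$, using $L^2(S,\mu)=\RR\oplus U$ in each variable. By symmetry, it is a linear combination of functions of the following kinds:
\begin{enumerate}
    \item[(a)] $f(s_1)+f(s_2)+f(s_3)$, where $f\in U$ and $f(\bar s)=f(s)$,
    \item[(b)] $f(\bar s_1)f(s_2)+f(\bar s_2)f(s_3)+f(\bar s_3)f(s_1)$, where $f\in U$,
    \item[(c)] the sum of the images of $f_1(s_1)f_2(s_2)f_3(s_3)$ under the six symmetries, where $f_i\in U$.
\end{enumerate}
Kinds (a) and (c) do not contribute to the quadratic form $\theta[\,\cdot\,]$, and a function of kind (b) contributes $\langle f,\cdot\,\rangle^2$. If $\theta\in\mathcal{O}$, diagonalizing this form shows that the coefficients of kind (b) can be taken nonnegative.

To produce elements of $\mathcal{R}$, give the vertices independent identically distributed types $\xi_a$. Given the types, label the pairs independently, so that $\gamma(a,b)=s$ has probability $\mu(s)(1+\epsilon h(\xi_a,\xi_b,s))$. Here $\epsilon$ is small, $h(\xi,\xi',\cdot\,)\in U$, and $h(\xi',\xi,s)=h(\xi,\xi',\bar s)$. The triangle law has density
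\[
    \mathbb{E}\prod_{i\in\ZZ/3\ZZ}\big(1+\epsilon h(\xi_i,\xi_{i+1},s_i)\big).
\]
We make three choices of $h$.
\begin{itemize}
    \item With a single type and $h=f(s)$ as in (a), the density is $1$ plus $\epsilon$ times (a), up to $O(\epsilon^2)$.
    \item With uniform types in $\{\pm1\}$ and $h=\xi f(s)+\xi'f(\bar s)$, it is $1$ plus $\epsilon^2$ times (b).
    \item Take uniform types in $\ZZ/3\ZZ\times\{\pm1\}$. Let $h((i,\xi),(i+1,\xi'),s)=\xi\xi'f_i(s)$, and let $h=0$ if the first coordinates agree. The density is $1$ plus $\epsilon^3/27$ times (c).
\end{itemize}
Since $\epsilon$ can have either sign, the closure of the convex cone $\bigcup_{T>0}T\cdot(\mathcal{R}-\mu^3)$ contains $\mathcal{O}$. A convex set contains the interior of its closure, so the cone itself contains $\mathcal{O}$. A compact subset of $\mathcal{O}$ lies in the convex hull of finitely many points of $\mathcal{O}$, and the convex sets $T\cdot(\mathcal{R}-\mu^3)$ increase with $T$. This proves~\eqref{eq:claim}.

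We now construct a labeling of $\ZZ/k\ZZ$ in which all vertices see the same labels. Choose a list of $(k-1)/2$ elements of $S$ in which each $s$ occurs $\mu(s)k/2+O(1)$ times. Put it in a uniformly random order $\sigma(1),\dots,\sigma(\frac{k-1}{2})$, and set $\sigma(-i):=\overline{\sigma(i)}$ and $\gamma(a,b):=\sigma(b-a)$. Apply a uniformly random permutation of the vertices, and call $q_k$ the resulting triangle law.

With probability $1-O(1/k)$, the three differences in a random triple are distinct up to sign. It follows that $q_k=\mu^3+O(1/k)$. Moreover, each label $s$ occurs $n_s=\mu(s)k+O(1)$ times on the edges leaving a given vertex, and $(\bar s_1,s_2)$ is a sample without replacement from these $k-1$ labels. For $f\in U$ of norm $1$, we thus have
\[
    q_k[f]=\frac{\big(\sum_sn_sf(s)\big)^2-\sum_sn_sf(s)^2}{(k-1)(k-2)}=-\frac1k+O(k^{-2}),
    \qquad
    p_k[f]\geq-\frac{C\lambda}{k}.
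\]
So the elements $\theta_k:=k(p_k-q_k)$ of $\mathcal{V}$ are bounded, and $\theta_k[f]\geq1-C\lambda-O(1/k)$.

As $C\lambda<1$, some compact subset of $\mathcal{O}$ contains a ball of fixed radius around $\theta_k$ for all large $k$. Let $T$ be given by~\eqref{eq:claim} for this subset. For large $k$, the subset contains $\theta_k+T(q_k-\mu^3)$, which is therefore equal to $T(u_k-\mu^3)$ for some $u_k\in\mathcal{R}$. This can be rewritten
\[
    p_k=\Big(1-\frac Tk\Big)q_k+\frac Tk\,u_k.
\]
Hence $p_k$ is the triangle law of a mixture of two exchangeable labelings.
\end{proof}

To pack the blocks, we use a result on matchings in hypergraphs. The {\it codegree} of two distinct vertices is the number of edges containing both.

\begin{prop}[Ehard, Glock, and Joos~{\cite[Theorem~1.2]{egj}}]\label{prop:egj}
Let $0<\delta<1$, let $R\geq2$ be an integer, and put $\varepsilon:=\delta/(50R^2)$. The following holds for all sufficiently large $\Delta$. Let $\HH$ be an $R$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1-\delta}$, and at most $\exp(\Delta^{\varepsilon^2})$ edges. Consider at most $\exp(\Delta^{\varepsilon^2})$ nonnegative functions $\varphi$ on its edges, each with total sum $\varphi(\HH)\geq\Delta^{1+\delta}\max\varphi$. Then there is a matching $\mathcal{M}$ such that, for each of these functions,
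\[
    \varphi(\mathcal{M})=(1\pm\Delta^{-\varepsilon})\,\varphi(\HH)/\Delta.
\]
\end{prop}

Given a labeling, we call a triple $\{a,b,c\}$ {\it good} if $(\gamma(a,b),\gamma(b,c),\gamma(c,a))$ is a relation, and {\it bad} otherwise. This does not depend on the order of $a,b,c$.

\begin{lemm}\label{lemm:packing}
There exist a set $P$ with a labeling $\gamma$, a family of triples called {\it marked}, and a family of colored blocks as in Lemma~\ref{lemm:blocks}, such that:
\begin{enumerate}
    \item[(i)] every bad triple is contained in a block, and no marked good triple is,
    \item[(ii)] for $j\leq4$, distinct $a_1,\dots,a_j\in P$, and $s_1,\dots,s_j\in S$, there is another point $x\in P$ such that $\gamma(a_i,x)=s_i$ for all $i$, and all the triples $\{a_i,a_{i'},x\}$ are marked.
\end{enumerate}
\end{lemm}

\begin{proof}
Since $C>2$, we can fix a large odd $k$ for which Lemma~\ref{lemm:law} holds and
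\[
    \kappa:=(k-2)\Big(1+\frac Ck\Big)>k.
\]
Let $D$ be the density of the random labeling of that lemma, with respect to independent labels of law $\mu$. Fix $c>0$ such that $cD\leq1$.

Let $P$ have $m$ elements. All asymptotics below are for $m\to\infty$, and are uniform. Label the pairs of $P$ independently with law $\mu$, and mark each triple independently with probability $1/\log m$. Given the labels, select each $k$-subset $B\subset P$ independently with probability $cD(\gamma|_B)$. Call $B$ {\it admissible} if it is selected and contains no marked triple.

In (ii), each point $x$ is suitable with probability at least a constant times $(\log m)^{-6}$, independently of the other points. As there are $O(m^4)$ conditions, (ii) holds with probability tending to $1$.

Let $A$ be a pair or an unmarked triple, and condition on the labels inside $A$. A given $k$-set containing $A$ is admissible with probability $(1-o(1))\,c\,D_A$, where $D_A$ is the corresponding marginal of $D$. For a pair, $D_A=1$. For a triple, $D_A$ is the value of $p_k/\mu^3$ at its labels. This value is at most $1+C/k$, with equality if $A$ is bad.

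The number of admissible sets containing $A$ is a function of independent variables indexed by subsets of $P$: the labels, the marks, and one uniform variable for each $k$-set. For $1\leq j\leq k-|A|$, there are $O(m^j)$ variables whose index has $j$ points outside $A$, and each of them affects this number by $O(m^{k-|A|-j})$. By the bounded differences inequality~\cite{mcdiarmid}, a deviation of $m^{k-|A|-1/3}$ from the mean has probability $\exp(-\Omega(m^{1/3}))$. We can thus fix an outcome where (ii) holds, where each pair lies in $o(m)$ marked triples, and where each pair or unmarked triple $A$ lies in
\begin{equation}\label{eq:count}
    \big(cD_A+o(1)\big)\frac{m^{k-|A|}}{(k-|A|)!}
\end{equation}
admissible sets.

Take a set $Z_0$ of $\lfloor m/\kappa\rfloor$ colors, and define a hypergraph $\HH$ as follows. Its vertices are the unmarked triples, and the couples $(e,z)$ where $e$ is a pair in $P$ and $z\in Z_0$. For each admissible $B$ and each $z\in Z_0$, it has an edge $[B,z]$ consisting of the triples in $B$ and the couples $(e,z)$ with $e\subset B$. A matching in $\HH$ is then a family of colored blocks that satisfies the first condition of Lemma~\ref{lemm:blocks}.

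By~\eqref{eq:count} and the definition of $\kappa$, the maximal degree of $\HH$ is
\[
    \Delta=(c+o(1))\frac{m^{k-2}}{(k-2)!},
\]
and every unmarked bad triple has degree $(1-o(1))\Delta$. An edge containing two given vertices has either at least four prescribed points, or at least three prescribed points and a prescribed color. So the codegrees are $O(m^{k-3})$, which is $o(\Delta^{1-1/k})$.

For a pair $e$, let $b_e$ be the number of unmarked bad triples containing $e$, and let $\varphi_e([B,z])$ be the number of those that lie in $B$. We have $\varphi_e\leq k$ and $\varphi_e(\HH)=(1-o(1))\Delta b_e$. Since $\Delta^{1/k}=O(m^{1-2/k})$, Proposition~\ref{prop:egj} applies with $\delta=1/k$ to the functions $\varphi_e$ such that $b_e\geq m/\log m$. It gives a matching whose blocks cover $(1-o(1))b_e$ of these triples, for each such $e$. Consequently every pair lies in $o(m)$ uncovered bad triples, marked or not.

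Make each uncovered bad triple a new block. Each new block shares a pair with $o(m)$ others. So we can color the new blocks greedily with $o(m)$ new colors, in such a way that two of the same color have at most one common point. Now (i) holds, and the total number of colors is $m/\kappa+o(m)$. This is less than $m/k$ for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:zuk}]
Let $K$ be the complex obtained from Lemmas~\ref{lemm:packing} and~\ref{lemm:blocks}. It remains to show that $\pi_1(K)\simeq\Gamma$. Fix a base point $o\in P$. All the triangles of $K$ are good, so multiplying labels along a path defines a homomorphism $\Phi:\pi_1(K,o)\to\Gamma$. We construct its inverse. Brackets denote homotopy classes of edge paths.

For $a\neq a'$, a {\it bridge} of type $s$ is a point $x$ with $\gamma(a,x)=\gamma(a',x)=s$. Bridges of all types exist by Lemma~\ref{lemm:packing}(ii). We claim that $[a,x,a']$ does not depend on the bridge $x$.

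Let $x\neq x'$ be bridges whose types have a common neighbor $u$ in the link graph. By~(ii), there is a bridge $y$ of type $u$ such that the four triples
\[
    \{a,x,y\},\quad\{a',x,y\},\quad\{a,x',y\},\quad\{a',x',y\}
\]
are marked and good. Indeed, if $x$ has type $s$ and $(\bar s,u,v)$ is a relation, we prescribe $\gamma(y,x)=v$, and similarly for $x'$. These four triples are triangles of $K$, so
\[
    [a,x,a']=[a,y,a']=[a,x',a'].
\]
The same argument with a single bridge $x$ gives a bridge $y$ of any adjacent type with the same class. Thus the class depends only on the type, and is the same for adjacent types. The claim follows since the link graph is connected.

Call this class $\iota_{aa'}$, and put $\iota_{aa}:=1$. We have $\iota_{a'a}=\iota_{aa'}^{-1}$. Using a common bridge for three points, we get $\iota_{aa'}\iota_{a'a''}=\iota_{aa''}$. The elements
\[
    g(a,b):=\iota_{oa}\,[a,b]\,\iota_{bo}
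\]
generate $\pi_1(K,o)$, and they satisfy $g(b,a)=g(a,b)^{-1}$ and $\Phi(g(a,b))=\gamma(a,b)$.

If $\gamma(a,x)=\gamma(a',x)$, then $[a,x]=\iota_{aa'}[a',x]$, so that $g(a,x)=g(a',x)$. By taking inverses, two edges with the same label and the same origin also give the same element. Now let $(a,b)$ and $(a',b')$ be two edges with the same label $s$ and $a\neq a'$. With a bridge $x$ of type $s$, we get
\[
    g(a,b)=g(a,x)=g(a',x)=g(a',b').
\]
So $g(a,b)$ depends only on $s=\gamma(a,b)$, and we denote it by $g_s$.

By (ii), each relation $(s_1,s_2,s_3)$ is carried by a marked triple. This triple is a triangle of $K$, so $g_{s_1}g_{s_2}g_{s_3}=1$. Hence $s\mapsto g_s$ defines a surjective homomorphism $\Gamma\to\pi_1(K,o)$. It is injective because $\Phi(g_s)=s$.
\end{proof}

\begin{coro}
Every finitely presented group embeds in $\pi_1(\LP)$ for some geometric lattice of rank $4$ with a generic weight.
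\end{coro}

\begin{proof}
We first check that adding a relator to a \.Zuk group gives a \.Zuk group. This can be done by steps of two kinds: adding new generators $u,\bar u$ together with a relation $(s_1,s_2,\bar u)$ where $s_1,s_2$ are old, and adding a relation $(s,s,\bar s)$. At each step, give the new relation and its symmetric images a total mass $\epsilon$. In the link graph, new vertices are adjacent only to old ones. So, as $\epsilon\to0$, the spectrum of the random walk tends to the old spectrum together with zeros. The condition is thus preserved for small $\epsilon$.

Let $\Gamma$ be an infinite hyperbolic \.Zuk group, which is nonelementary since it has property~(T). Let $G$ be finitely presented. By a theorem of Olshanskii~\cite{olshanskii}, every countable group embeds in a quotient of $\Gamma$, so $G$ does. Lift the generators of $G$ to $\Gamma$, and let $\Gamma'$ be the quotient of $\Gamma$ by the finitely many relators of $G$ written in these lifts. Then $\Gamma'$ is a \.Zuk group, and the embedding of $G$ factors through it. We conclude with Theorem~\ref{theo:zuk}.
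\end{proof}

\begin{coro}\label{coro:homology}
Let $r\geq4$. An abelian group is isomorphic to $\tilde H_{r-3}(\LP;\ZZ)$ for some geometric lattice of rank $r$ with a generic weight if and only if it is finite. In particular, all the posets $\LP$ of rank $r$ lattices are Cohen-Macaulay over a given field if and only if this field has characteristic $0$.
\end{coro}

\begin{proof}
These groups are finite by Theorem~\ref{theo:CM}. For $r=4$, every finite abelian group occurs by Theorem~\ref{theo:zuk}. The lattice of rank $2$ with three atoms of weights $1,1,-2$ has two positive flats. By Proposition~\ref{prop:join}, a parallel connection with this lattice increases the rank by $1$ and suspends $\LP$. The result follows by induction on $r$.
\end{proof}

\section{Lefschetz sections}
\label{sec:lefschetz}

Let $Y\subset\RR^N$ be a finite polyhedral complex. We call it {\it smooth of dimension $n$} if, at each point $x\in Y$, the support of the tangent fan $T_xY$ is linearly isomorphic to $B(\LL)$ for some geometric lattice $\LL$ of rank $n+1$. Smooth tropical varieties in $\RR^N$, and in particular Bergman fans, have this property. The only fact we need about a tropical hypersurface is that its complement is a finite disjoint union of open convex polyhedra. We write $H^{\BM}_*$ for Borel-Moore homology.

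The idea that positive flat posets are the local Morse data for a tropical Lefschetz theorem comes from~\cite{ab}. It can be implemented by filtering a cellular chain complex, without any assumption of general position.

\begin{theo}\label{theo:lefschetz}
Let $Y\subset\RR^N$ be smooth of dimension $n\geq1$. For every open convex polyhedron $O\subset\RR^N$, we have $H_i^{\BM}(Y\cap O;\QQ)=0$ for $i<n$. Consequently, for every tropical hypersurface $H$, the map
\[
    H_i^{\BM}(Y\cap H;\QQ)\longrightarrow H_i^{\BM}(Y;\QQ)
\]
is an isomorphism for $i\leq n-2$ and is surjective for $i=n-1$.
\end{theo}

\begin{proof}
Write $O=\{x:l_1(x)>0,\dots,l_p(x)>0\}$ with affine forms $l_i$, and let $g(x):=|x|^2+\sum_i1/l_i(x)$. This function is smooth and strictly convex on $O$, with compact sublevel sets.

If a cell $\sigma$ of $Y$ meets $O$, then its relative interior meets $O$ in an open cell of the same dimension. So the Borel-Moore homology of $Y\cap O$ is computed by a cellular chain complex with one generator for each such $\sigma$. Let $x_\sigma$ be the unique point where $g$ attains its minimum on $\sigma\cap O$. If $\tau$ is a face of $\sigma$ that meets $O$, then $g(x_\tau)\geq g(x_\sigma)$, with equality only if $x_\tau=x_\sigma$. The values $g(x_\sigma)$ therefore define a filtration of the chain complex. The associated graded complex is a direct sum of complexes $C_x$, where $C_x$ is spanned by the cells with $x_\sigma=x$.

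By convexity, we have $x_\sigma=x$ if and only if $x\in\sigma$ and the differential $dg_x$ is nonnegative on the tangent cone of $\sigma$ at $x$. So $C_x$ is the chain complex of the subfan of $T_xY$ formed by the cones contained in $\{dg_x\geq0\}$. Its homology in degree $i$ is the reduced homology in degree $i-1$ of the link of this subfan.

If $C_x\neq0$, then $dg_x$ vanishes on the lineality space of $T_xY$. By Lemma~\ref{lemm:half}, the link of the subfan is then homotopy equivalent to $\LL^{\geq0}$, where $\LL$ has rank $n+1$ and the weight is given by $dg_x$. By Theorem~\ref{theo:CM}, the rational homology of $C_x$ is concentrated in degree $n$. This proves the first statement.

It follows that $H_i^{\BM}(Y\setminus H;\QQ)=0$ for $i<n$. The second statement is then given by the long exact sequence of the closed subset $Y\cap H$ of $Y$.
\end{proof}

\begin{prop}
There are a Bergman fan $Y$ of dimension $6$ and a tropical hypersurface $H$ transverse to it such that the map $H_4^{\BM}(Y\cap H;\ZZ)\to H_4^{\BM}(Y;\ZZ)$ is not injective.
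\end{prop}

\begin{proof}
Let $\LL$ be the parallel connection of two copies of the Witt design. It has rank $7$. Take a generic weight $\omega$ as in Proposition~\ref{prop:join}, with integer values. By Theorem~\ref{theo:witt} and the K\"unneth formula for joins, we have $\tilde H_3(\LP;\ZZ)\simeq\ZZ/2\ZZ$.

Let $Y:=B(\LL)$ and $H:=\{\omega=-1\}$. This affine hyperplane is the tropical hypersurface of a binomial. It is transverse to all the cones of $Y$, since it does not contain the origin. The link $\Lambda$ of $Y$ has its reduced homology in degree $5$, so $H_i^{\BM}(Y;\ZZ)=0$ for $i<6$.

Put $\Lambda_+:=\Lambda\cap\{\omega\geq0\}$. Radial projection shows that $Y\cap\{\omega<-1\}$ is homeomorphic to $(\Lambda\setminus\Lambda_+)\times\RR$. Using Lemma~\ref{lemm:half}, we get
\[
    H_5^{\BM}\big(Y\cap\{\omega<-1\};\ZZ\big)\simeq H_4(\Lambda,\Lambda_+;\ZZ)\simeq\tilde H_3(\LP;\ZZ)\simeq\ZZ/2\ZZ.
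\]
This group is a direct summand of $H_5^{\BM}(Y\setminus H;\ZZ)$, which is isomorphic to $H_4^{\BM}(Y\cap H;\ZZ)$ by the long exact sequence. So the latter group is nonzero, whereas $H_4^{\BM}(Y;\ZZ)=0$.
\end{proof}

\section{Final remarks}

Several questions remain open.

Our counterexamples are abstract matroids, and we make no claim about their representability. We do not know whether the conjecture of Mikhalkin and Ziegler holds for intersection lattices of complex hyperplane arrangements. The intersection lattices of finite Coxeter groups, which are the maximal intervals of the parabolic coset posets of~\cite{djv}, are a natural first case to examine.

By Theorems~\ref{theo:T} and~\ref{theo:zuk}, the class of groups $\pi_1(\LP)$ in rank $4$ lies between the \.Zuk groups and the finitely presented groups with property~(T). The constant $\frac12$ of \.Zuk's criterion is exactly what the construction requires in~\eqref{eq:C}, which suggests asking whether every group in this class is a \.Zuk group.

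Finally, the parallel connection of $j$ copies of the Witt design has rank $3j+1$, and its positive flat poset has torsion in degree $2j-1$. So the connectivity of $\LP$ can be as small as about $2r/3$. We do not know the best general lower bound, nor whether $\LP$ is always simply connected when $r\geq5$.

\begin{thebibliography}{99}

\bibitem{ab} K.~Adiprasito and A.~Bj\"orner, Filtered geometric lattices and Lefschetz Section Theorems over the tropical semiring, preprint, arXiv:1401.7301.

\bibitem{ahk} K.~Adiprasito, J.~Huh, and E.~Katz, Hodge theory for combinatorial geometries, {\it Ann. of Math.} 188 (2018), 381--452.

\bibitem{adh} F.~Ardila, G.~Denham, and J.~Huh, Lagrangian geometry of matroids, {\it J. Amer. Math. Soc.} 36 (2023), 727--794.

\bibitem{ak} F.~Ardila and C.~Klivans, The Bergman complex of a matroid and phylogenetic trees, {\it J. Combin. Theory Ser. B} 96 (2006), 38--49.

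\bibitem{bs} W.~Ballmann and J.~\'Swi\k{a}tkowski, On $L^2$-cohomology and property (T) for automorphism groups of polyhedral cell complexes, {\it Geom. Funct. Anal.} 7 (1997), 615--645.

\bibitem{bhs} J.~Bastidas, C.~Hohlweg, and F.~Saliola, The primitive Eulerian polynomial, {\it Comb. Theory} 4 (2024).

\bibitem{bhv} B.~Bekka, P.~de la Harpe, and A.~Valette, {\it Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem{bjorner} A.~Bj\"orner, Positive sum systems, in {\it Combinatorial Methods in Topology and Algebra}, Springer INdAM Series 12, 2015.

\bibitem{cvl} P.~J.~Cameron and J.~H.~van Lint, {\it Designs, Graphs, Codes and their Links}, Cambridge University Press, 1991.

\bibitem{cmsz} D.~I.~Cartwright, A.~M.~Mantero, T.~Steger, and A.~Zappa, Groups acting simply transitively on the vertices of a building of type $\tilde A_2$, I, {\it Geom. Dedicata} 47 (1993), 143--166.

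\bibitem{djv} T.~Douvropoulos and M.~Josuat-Verg\`es, Homology character of the parabolic coset poset, arXiv preprint, September 2025.

\bibitem{egj} S.~Ehard, S.~Glock, and F.~Joos, Pseudorandom hypergraph matchings, {\it Combin. Probab. Comput.} 29 (2020), 868--885.

\bibitem{folkman} J.~Folkman, The homology groups of a lattice, {\it J. Math. Mech.} 15 (1966), 631--636.

\bibitem{garland} H.~Garland, $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups, {\it Ann. of Math.} 97 (1973), 375--423.

\bibitem{kk} M.~Kotowski and M.~Kotowski, Random groups and property (T): \.Zuk's theorem revisited, {\it J. Lond. Math. Soc.} 88 (2013), 396--416.

\bibitem{mcdiarmid} C.~McDiarmid, On the method of bounded differences, in {\it Surveys in Combinatorics, 1989}, Cambridge University Press, 148--188.

\bibitem{mz} G.~Mikhalkin and G.~M.~Ziegler, problem posed at Oberwolfach (2008), as recorded in~\cite{ab}.

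\bibitem{olshanskii} A.~Yu.~Olshanskii, SQ-universality of hyperbolic groups, {\it Sb. Math.} 186 (1995), 1199--1211.

\bibitem{oxley} J.~Oxley, {\it Matroid Theory}, second edition, Oxford University Press, 2011.

\bibitem{payne} S.~Payne, Boundary complexes and weight filtrations, {\it Michigan Math. J.} 62 (2013), 293--322.

\bibitem{sw} K.~Shaw and A.~Werner, On the birational geometry of matroids, {\it Math. Z.} 303 (2023).

\bibitem{wachs} M.~L.~Wachs, Poset topology: tools and applications, in {\it Geometric Combinatorics}, IAS/Park City Math. Ser. 13, Amer. Math. Soc., 2007, 497--615.

\bibitem{zuk} A.~\.Zuk, Property (T) and Kazhdan constants for discrete groups, {\it Geom. Funct. Anal.} 13 (2003), 643--670.

\end{thebibliography}

\end{document}
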